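\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\title{W$^*$-superrigidity and Bi-exactness of Real Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathfrak{E}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
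\newtheorem{framework}[theorem]{Framework}

\begin{document}

\begin{abstract}
We prove that every cocompact lattice $\Gamma$ in the isometry group of real hyperbolic $n$-space, $n \ge 6$, is W$^*$-superrigid: a countable group with the same von Neumann algebra as $\Gamma$ is isomorphic to $\Gamma$. In particular, a closed hyperbolic manifold of dimension at least six is determined by the $\mathrm{II}_1$ factor of its fundamental group. The proof combines bi-exactness with a Mostow type theorem for von Neumann couplings.
\end{abstract}

\maketitle

\section{Introduction}

The left regular representation of a countable group $\Gamma$ generates the group von Neumann algebra $L\Gamma$. A basic problem is to decide when the group can be recovered from the algebra. We use the following strong form of recovery.

\begin{definition}
A countable group $\Gamma$ is \textbf{W$^*$-superrigid} if, for every countable group $\Lambda$ and every $*$-isomorphism $\Theta \colon L\Gamma \to L\Lambda$, there exist an isomorphism $\phi \colon \Gamma \to \Lambda$, a character $\chi \colon \Gamma \to \mathbb{T}$ and a unitary $w \in L\Lambda$ such that
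\[
 \Theta(u_g) = \chi(g)\, w v_{\phi(g)} w^*, \quad g \in \Gamma .
\]
Here $u_g$ and $v_h$ are the canonical unitaries.
\end{definition}

All infinite amenable ICC groups have the same algebra (Connes \cite{Connes}). The first W$^*$-superrigid groups were constructed by Ioana, Popa and Vaes \cite{IPV}. For lattices in simple Lie groups, W$^*$-superrigidity is the operator algebraic counterpart of Mostow rigidity \cite{Mostow}.

Lattices of real rank one are bi-exact. Ozawa used this property to prove that their factors are solid \cite{Ozawa}. Sako \cite{Sako} carried it over to measure equivalence couplings, where it locates subgroups with non-amenable centralizers. He thereby recovered, up to measure equivalence, the constituents of certain direct products, wreath products and amalgams. A hyperbolic group has no infinite subgroup with non-amenable centralizer, so that method gives no information inside a single lattice.

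In this paper we use bi-exactness to control cocycles instead of centralizers, and we recover the lattice itself.

\section{Main results}

Throughout the paper, $\HH$ is the real hyperbolic space of dimension $n \ge 2$, $G$ is its full isometry group, and $\Gamma \subset G$ is a cocompact lattice, possibly with torsion. We fix $o \in \HH$ and write
\[
 Q = n-1, \qquad |g| = d(o, go), \qquad B_r = \{ g \in \Gamma \mid |g| \le r \} .
\]
We first state a rigidity principle for couplings, then the estimate which makes it applicable, and then the consequences.

\subsection{Rigidity of von Neumann Couplings}

The following is a special case of a notion of Ishan, Peterson and Ruth \cite{IPR}. When the algebra is abelian, it is a measure equivalence coupling.

\begin{definition}
A \textbf{von Neumann self-coupling} of $\Gamma$ consists of a von Neumann algebra $\M$ with separable predual, a faithful normal semifinite trace $\Tr$, commuting trace preserving $\Gamma$-actions $\alpha, \beta$, and a projection $e \in \M$ with
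\[
 \sum_{g \in \Gamma} \alpha_g(e) = \sum_{k \in \Gamma} \beta_k(e) = 1, \qquad \Tr(e) < \infty .
\]
It is \textbf{ergodic} if $\M^\alpha \cap \M^\beta = \C$. It is \textbf{taut} if there is a projection valued measure $q$ on $G$, with values in $\M$ and $q(G) = 1$, such that $\alpha_g \beta_k (q(A)) = q(k A g^{-1})$.
\end{definition}

\begin{theorem}[Section \ref{Section; Couplings}]\label{Theorem; Taut}
An ergodic von Neumann self-coupling of $\Gamma$ is taut, provided that
\begin{equation}\label{Equation; Hypothesis}
 \liminf_{r \to \infty} \frac{1}{|B_r|} \sum_{g, k \in B_r} \Tr(e\, \alpha_g \beta_k(e)) > 0 .
\end{equation}
\end{theorem}

The use of self-couplings to study an unknown group is due to Furman \cite{Furman}. The word ``taut'' comes from Bader, Furman and Sauer \cite{BFS}, who proved tautness of integrable measure equivalence couplings for $n \ge 3$. Theorem \ref{Theorem; Taut} is modelled on Sullivan's theorem that an equivariant non-singular boundary map is M\"obius \cite{Sullivan}. Here the values of the boundary map are operators, and we have to prove that they commute. That step is in the spirit of Goswami's theorem that connected manifolds have no genuine smooth quantum symmetry \cite{Goswami}, although we do not use his result.

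\subsection{Results on Correlation of Balls}

If $L\Gamma = L\Lambda$, the two groups give two orthonormal bases of one Hilbert space. Let $P_r$ be the projection onto the span of $\{u_g \mid g \in B_r\}$. The next theorem says that a definite proportion of its Hilbert--Schmidt norm lies on the diagonal of the other basis.

\begin{theorem}[Section \ref{Section; Correlation}]\label{Theorem; Correlation}
Suppose that $n \ge 6$ and that $L\Gamma = L\Lambda$ for a countable group $\Lambda$. Then
\[
 \liminf_{r \to \infty} \frac{1}{|B_r|} \sum_{h \in \Lambda} \| P_r v_h \|_2^4 > 0 .
\]
\end{theorem}

No decay of Fourier coefficients is assumed. The proof uses the Gaussian version \cite{PS, Sinclair} of Popa's malleable deformations \cite{Popa}, and Shalom's principle that representations of $\Gamma$ with rapidly decaying coefficients have no first cohomology \cite{Shalom}. It also uses the convexity of a two-variable Poincar\'e series, as in Bishop--Steger \cite{BS} and Burger \cite{Burger}.

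\subsection{Results on Group von Neumann Algebras}

\begin{theorem}[Section \ref{Section; Superrigidity}]\label{Theorem; Main}
For $n \ge 6$, every cocompact lattice in $\mathrm{Isom}(\HH^n)$ is W$^*$-superrigid.
\end{theorem}

\begin{corollary}\label{Corollary; Main}
Let $n \ge 6$.
\begin{enumerate}
\item Two closed hyperbolic manifolds, one of which has dimension $n$, are isometric if and only if their fundamental groups have isomorphic von Neumann algebras.
\item $\mathrm{Out}(L\Gamma) \cong \mathrm{Hom}(\Gamma, \mathbb{T}) \rtimes \mathrm{Out}(\Gamma)$.
\item If $\Lambda$ is a countable group with $C^*_\lambda(\Lambda) \cong C^*_\lambda(\Gamma)$, then $\Lambda \cong \Gamma$.
\end{enumerate}
\end{corollary}

The W$^*$-superrigid groups of \cite{IPV, BV, CI, CIOS} are built from wreath type extensions or amalgams, and none is a lattice in a simple Lie group. In rank one, Cowling and Haagerup showed that the factor of a lattice in $\mathrm{Sp}(n,1)$ remembers $n$ \cite{CH}. The factors in Theorem \ref{Theorem; Main} were known to be strongly solid (Sinclair \cite{Sinclair}).

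The assumption $n \ge 6$ is used only through the inequality $3Q/4 < Q-1$. We do not treat $n = 3, 4, 5$, non-uniform lattices, or amplifications.

\section{Hyperbolic Space and Bi-exactness}

\subsection{The Light Cone}
Equip $V = \R^{n+1}$ with the form $[x,y] = x_0 y_0 - x_1 y_1 - \dots - x_n y_n$, and put
\[
 \HH = \{ z \mid [z,z] = 1,\ z_0 > 0 \}, \quad
 \Cone = \{ x \mid [x,x] = 0,\ x_0 > 0 \}, \quad
 \Sp = \Cone / \R_+ .
\]
Then $\cosh d(z,z') = [z,z']$, and $G$ consists of the linear maps preserving the form and $\HH$. We take $o = (1,0,\dots,0)$. For $x, y \in \Cone$ we have $[x,y] \ge 0$, with equality exactly when $x$ and $y$ are proportional. We denote by $\nu$ the rotation invariant probability measure on $\Sp$.

We have $|B_r| \asymp e^{Qr}$. Orbit counting in sectors (see \cite{Roblin}) gives
\begin{equation}\label{Equation; Counting}
 \lim_{r \to \infty} e^{-Qr} \sum_{g \in \Gamma} f(e^{-r} g o) = \int_\Cone f(x)\, dx, \quad f \in C_c(V \setminus \{0\}),
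\end{equation}
where $dx$ is a suitably normalized $G$-invariant measure on $\Cone$. Dilation by $r$ multiplies this measure by $r^Q$.

\subsection{Bi-exactness and Weak Amenability}
We refer to \cite[Chapters 12 and 15]{BO}. A unitary representation is \textbf{tempered} if it is weakly contained in the regular representation. A positive definite function is tempered if its GNS representation is.

A countable group $\Lambda$ is \textbf{bi-exact} if the left-right action of $\Lambda \times \Lambda$ on the spectrum of $\ell^\infty \Lambda / c_0 \Lambda$ is amenable. The full and reduced crossed products then agree, which gives the following.
\begin{enumerate}
\item[(B)] A unitary representation of $\Lambda \times \Lambda$ which is covariant with a unital representation of $\ell^\infty \Lambda / c_0 \Lambda$ is tempered.
\end{enumerate}
We use \textbf{weak amenability} in the following form.
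\begin{enumerate}
\item[(W)] There are maps $m_i \colon L\Lambda \to \C\Lambda$, with uniformly bounded cb-norms, which converge to the identity pointwise $\sigma$-weakly.
\end{enumerate}

The lattice $\Gamma$ is ICC, bi-exact \cite{BO} and weakly amenable \cite{CH}. Each of these properties depends only on the group von Neumann algebra. For weak amenability this is Haagerup's theorem \cite[Section 12.3]{BO}, and for bi-exactness it is a theorem of Ding and Peterson \cite{DP}. Thus every $\Lambda$ with $L\Lambda \cong L\Gamma$ is ICC and satisfies (B) and (W).

\section{Exponents of Unitary Representations}

For a vector $\xi$ in a unitary representation $\rho$, we write $\varphi_\xi(g) = \langle \rho(g) \xi, \xi \rangle$. Ultraproducts are taken along a fixed free ultrafilter $\omega$ on $\mathbb{N}$. The letter $C$ denotes constants which may change from line to line.

\subsection{Decay of Coefficients}

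\begin{definition}
The \textbf{exponent} $\delta(\rho)$ of a unitary representation of $\Gamma$ is the infimum of the numbers $a > Q/2$ for which the vectors $\xi$ with $\sum_g e^{-a|g|} |\varphi_\xi(g)| < \infty$ form a total set.

A vector $\xi$ in a unitary representation of any countable group is \textbf{half-tempered} if $|\varphi_\xi|^2 \le \psi$ pointwise, for some tempered positive definite function $\psi$. The representation is half-tempered if such vectors form a total set.
\end{definition}

The next lemma adapts an argument of Cowling, Haagerup and Howe \cite{CHH}.

\begin{lemma}\label{Lemma; Uniform}
If $a > \delta(\rho)$, then
\begin{equation}\label{Equation; Uniform}
 \sum_{g \in \Gamma} e^{-a|g|} |\langle \rho(g) \xi, \eta \rangle| \le C \|\xi\| \|\eta\|
\end{equation}
for all vectors $\xi, \eta$. Consequently:
\begin{enumerate}
\item Subrepresentations and ultrapowers of $\rho$ have exponent at most $\delta(\rho)$.
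\item If $\delta(\rho) < Q$, then $\rho$ has no almost invariant vectors.
\item If $\rho$ is half-tempered, then $\delta(\rho) \le 3Q/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta(\rho) < b < a$. Fix $g \in \Gamma$ and integers $0 \le i \le j$. By hyperbolicity, there are at most $C e^{Q(j-i)}$ elements $k$ with $|k| \in [j, j+1)$ and Gromov product $(ko | go)_o \in [i, i+1)$. Since $2b > Q$, we get
\[
 \sum_{k \in B_r} e^{-b|k^{-1} g|}
 \le C \sum_{0 \le i \le j \le r} e^{Q(j-i) - b(|g| + j - 2i)}
 \le C e^{br} e^{-b|g|} .
\]
Let $f$ be supported on $B_r$ with $|f| \le 1$. Iteration gives
\[
 |(f^* * f)^{*m}(g)| \le (C e^{br})^{2m} e^{-b|g|} .
\]
Hence $\limsup_m \langle \rho(f^* * f)^m \xi, \xi \rangle^{1/2m} \le C e^{br}$ for a total set of vectors. The spectral theorem gives $\|\rho(f)\| \le C e^{br}$. By choosing the phases of $f$, we get $\sum_{g \in B_r} |\langle \rho(g)\xi, \eta \rangle| \le C e^{br} \|\xi\| \|\eta\|$. This implies (\ref{Equation; Uniform}).

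Assertions (1) and (2) follow from Fatou's lemma. Since the regular representation has exponent $Q/2$, Fatou's lemma also gives $\sum_g e^{-a_1|g|} |\psi(g)| < \infty$ for tempered $\psi$ and $a_1 > Q/2$. If $|\varphi_\xi|^2 \le \psi$ and $a_2 > Q$, then
\[
 \Bigl( \sum_g e^{-(a_1 + a_2)|g|/2} |\varphi_\xi(g)| \Bigr)^2
 \le \sum_g e^{-a_1|g|} \psi(g) \sum_g e^{-a_2|g|} < \infty .
\]
This proves (3).
\end{proof}

\subsection{Equivariant Maps and First Cohomology}
Fix a bounded fundamental domain $D \subset \HH$, and normalize the volume so that $D$ has measure one. Let $L^2(\rho)$ be the Hilbert space of maps $F$ on $\HH$ with $F(gz) = \rho(g) F(z)$ and $\|F\|^2 = \int_D \|F(z)\|^2 dz < \infty$. The energy $E(F) = \int_D |dF|^2$ is the quadratic form of the non-negative Laplacian $\square_\rho$.

Let $\dis(\xi)$ be the maximum of $\|\rho(g)\xi - \xi\|$ over a fixed finite generating set. The following hold with a constant independent of $\rho$.
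\begin{enumerate}
\item[(P1)] If $\xi = \int_D F$, then $\int_D \|F - \xi\|^2 + \dis(\xi)^2 \le C E(F)$.
\item[(P2)] For every $\xi$, there is $F$ with $\int_D \|F - \xi\|^2 + E(F) \le C \dis(\xi)^2$.
\end{enumerate}
The first is the Poincar\'e inequality on a large ball. For the second, take $F(z) = \sum_g f(g^{-1} z) \rho(g) \xi$, where the translates of $f \in C_c^\infty(\HH)$ form a partition of unity.

The following is a variant of Shalom's result \cite{Shalom}.

\begin{lemma}\label{Lemma; Vanishing}
If $\delta(\rho) < Q - 1$, then $H^1(\Gamma, \rho) = 0$.
\end{lemma}

\begin{proof}
Consider an affine action with linear part $\rho$. A partition of unity gives a smooth equivariant map from $\HH$ to the affine space. By Lemma \ref{Lemma; Uniform} and (P1), $\square_\rho$ is invertible, so we can correct this map to an equivariant harmonic map $F$. It suffices to show that $F$ is constant.

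The average $\int_{\Gamma \backslash G} \|F(gz) - F(gz')\|^2 dg$, for the invariant probability measure, is a function $f(r)$ of $r = d(z,z')$. Its Laplace--Beltrami derivative in $z$ is the constant $2E(F)$. By the divergence theorem, $f'(r) \to 2E(F)/Q$ as $r \to \infty$.

Differentiate the average once in $z$ and once in $z'$, along parallel unit vectors perpendicular to the geodesic between them. The first derivatives of the distance vanish, and its mixed derivative is $-1/\sinh r$. Therefore
\[
 \frac{f'(r)}{\sinh r} \le 2 \int_{\Gamma \backslash G} N(gz, gz')\, dg ,
\]
where $N(z,z')$ is the norm of the bilinear form $\langle dF_z(\cdot), dF_{z'}(\cdot) \rangle$. Take $\delta(\rho) < a < Q-1$ and integrate against $e^{-a d(z,z')} dz'$. The right side gives at most
\[
 C \int_D \int_D \sum_{g \in \Gamma} e^{-a|g|} N(z, gz')\, dz\, dz' ,
\]
which is finite by (\ref{Equation; Uniform}). The left side diverges unless $E(F) = 0$.
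\end{proof}

\section{Ultraproducts of Bimodules}

\begin{framework}\label{Framework}
We have $M = L\Gamma = L\Lambda$, with trace $\tau$ and canonical unitaries $u_g$ $(g \in \Gamma)$, $v_h$ $(h \in \Lambda)$. The comultiplication $\Delta \colon M \to M \ovt M$ is given by $\Delta(v_h) = v_h \otimes v_h$. We put
\[
 \pi_g = \Delta(u_g), \qquad b(g,h) = |\tau(u_g v_h^*)|^2, \qquad p(g,k) = \sum_{h \in \Lambda} b(g,h) b(k,h) .
\]
\end{framework}

The matrices $b$ and $p$ are doubly stochastic. Expanding in the two bases, we get
\begin{equation}\label{Equation; Fourier}
 \pi_g = \sum_{k \in \Gamma} x_{g,k} \otimes u_k, \quad \|x_{g,k}\|_2^2 = p(g,k), \quad
 \sum_{h} \|P_r v_h\|_2^4 = \sum_{g,k \in B_r} p(g,k) .
\end{equation}

A unitary representation $\sigma$ of $\Gamma$ defines the usual $M$-bimodule $H_\sigma \otimes L^2 M$, with
\[
 u_g (\zeta \otimes x) y = \sigma(g)\zeta \otimes u_g x y .
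\]
Let $I(\sigma)$ be the representation $\xi \mapsto v_h \xi v_h^*$ of $\Lambda$ on it. Exchanging the groups, we get a representation $I'(\rho)$ of $\Gamma$ from a representation $\rho$ of $\Lambda$.

The next lemma measures the failure of $I$ to commute with ultraproducts. Its treatment of the normal part follows Ozawa \cite{Ozawa, Ozawa2}. The singular part is where the square root is lost.

\begin{lemma}\label{Lemma; Ultraproduct}
Let $\sigma_j$ be representations of $\Gamma$ with ultraproduct $\sigma_\omega$. Then $I(\sigma_\omega)$ is naturally a subrepresentation of $\prod_\omega I(\sigma_j)$, and its orthogonal complement is half-tempered. The same holds for $I'$.
\end{lemma}

\begin{proof}
We use only (B) and (W), so it is enough to treat $I$. The space $\K = \prod_\omega (H_{\sigma_j} \otimes \ell^2 \Gamma)$ has commuting left and right actions of $M$, which need not be normal. For $x, y \in M$ and a bounded sequence $\zeta_j$, the series
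\[
 x (\zeta_j \otimes 1) y = \sum_g \tau(x u_g^*)\, \sigma_j(g) \zeta_j \otimes u_g y
\]
converges uniformly in $j$. Thus $H_{\sigma_\omega} \otimes \ell^2\Gamma$, with its usual actions, is a sub-bimodule of $\K$. Let $\K_\infty$ be its orthogonal complement. It is the direct sum of three sub-bimodules: one on which both actions are normal, one on which the right action is singular, and one on which the left action is singular. We show that each vector in each summand is half-tempered.

The algebra $\ell^\infty \Gamma$ acts covariantly on $\K_\infty$, and $c_0\Gamma$ acts as zero. By (B), the representation of $\C\Gamma \otimes \C\Gamma^{\mathrm{op}}$ on $\K_\infty$ is continuous for the minimal tensor norm. On the summand where both actions are normal, we compose with $m_i \otimes m_{i'}$ and let $i$ and then $i'$ tend to infinity. By (W), the continuity extends to the algebraic tensor product $M \otimes M^{\mathrm{op}}$. Hence the representation of $\Lambda$ on this summand is tempered, and $|\varphi_\xi|^2$ is itself a tempered positive definite function.

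Now let $\xi = (\xi_j)$, with $\|\xi_j\| = 1$, lie in the summand where the right action is singular. Define unit vectors $a_j \in L^2(M)_+$ by $\langle \xi_j x, \xi_j \rangle = \tau(a_j^2 x)$, and let $a$ be their weak limit. Since $\|xa\|_2 \le \lim_\omega \|x a_j\|_2$, the normal functional $\tau(a^2\, \cdot\,)$ is dominated by a singular state. So $a = 0$. Regarding the $a_j$ as vectors of $\ell^2\Lambda$, we see from (B) for $\Lambda$ that
\[
 \psi(h) = \lim_\omega \tau(v_h a_j v_h^* a_j)
\]
is a tempered positive definite function.

Put $a_j' = v_h a_j v_h^*$. By polar decomposition, $\xi_j = W a_j$ and $v_h \xi_j v_h^* = W' a_j'$ for right $M$-modular partial isometries $W, W'$ defined on $L^2 M$. Since $W^* W'$ is a contraction in $M$, H\"older's inequality gives
\[
 |\langle v_h \xi_j v_h^*, \xi_j \rangle| \le \| a_j' a_j \|_1
 \le \|a_j'^{1/2}\|_4\, \| a_j'^{1/2} a_j^{1/2} \|_2\, \|a_j^{1/2}\|_4 = \tau(a_j' a_j)^{1/2} .
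\]
Therefore $|\varphi_\xi|^2 \le \psi$. The left singular summand is treated in the same way.
\end{proof}

\begin{lemma}\label{Lemma; Half}
If a representation $\rho$ of $\Lambda$ is half-tempered, then so is $I'(\rho)$.
\end{lemma}

\begin{proof}
For a positive definite function $\psi = \varphi_\eta$ on $\Lambda$, the function
\[
 \hat\psi(g) = \sum_h b(g,h) \psi(h) = \varphi_{\eta \otimes 1}(g)
\]
is positive definite on $\Gamma$. It is summable if $\psi$ is finitely supported. By taking bounded pointwise limits, we see that $\hat\psi$ is tempered whenever $\psi$ is.

Suppose $|\varphi_\xi|^2 \le \psi$, and let $l \in \Gamma$. Then
\[
 \varphi_{\xi \otimes u_l}(g) = \sum_h \varphi_\xi(h)\, \tau(u_g v_h^*)\, \overline{\tau(u_{lgl^{-1}} v_h^*)} .
\]
The Cauchy--Schwarz inequality gives $|\varphi_{\xi \otimes u_l}|^2 \le \hat\psi$.
\end{proof}

We now compose the two constructions. For a representation $\sigma$ of $\Gamma$, regard $H_\sigma \otimes L^2(M \ovt M)$ as an $M \ovt M$-bimodule in which $x \otimes u_k$ acts on the left by $\sigma(k) \otimes x \otimes u_k$. Let $J(\sigma)$ be the representation $\xi \mapsto \pi_g \xi \pi_g^*$ of $\Gamma$ on it. For $y \in M$ unitary and $l \in \Gamma$, (\ref{Equation; Fourier}) gives
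\[
 \varphi_{\zeta \otimes y \otimes u_l}(g) = \sum_k \varphi_\zeta(k) \langle x_{g,k}\, y,\ y\, x_{g, l^{-1}kl} \rangle .
\]
It follows that
\begin{align}
 \varphi_{\zeta \otimes 1 \otimes 1}(g) &= \sum_k p(g,k) \varphi_\zeta(k), \label{Equation; J1} \\
 |\varphi_{\zeta \otimes y \otimes u_l}(g)| &\le \frac12 \sum_k p(g,k) \bigl( |\varphi_\zeta(k)| + |\varphi_\zeta(lkl^{-1})| \bigr) . \label{Equation; J2}
\end{align}

\begin{proposition}\label{Proposition; J}
The representation $J(\sigma_\omega)$ is naturally a subrepresentation of $\prod_\omega J(\sigma_j)$, and its orthogonal complement has exponent at most $3Q/4$.
\end{proposition}

\begin{proof}
The unitary $(\zeta \otimes x) \otimes v_h \mapsto \zeta \otimes v_h \otimes x v_h$ carries the left and right actions of $v_{h'}$ on the bimodule defining $I'(I(\sigma))$ to those of $\Delta(v_{h'})$. So it identifies $I'(I(\sigma))$ with $J(\sigma)$. It does not act on the factor $H_\sigma$. Applying Lemma \ref{Lemma; Ultraproduct} twice, we get
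\[
 \prod\nolimits_\omega J(\sigma_j) = J(\sigma_\omega) \oplus I'(R) \oplus R' ,
\]
with $R$ and $R'$ half-tempered. We conclude by Lemmas \ref{Lemma; Half} and \ref{Lemma; Uniform}.
\end{proof}

\section{Correlation of Balls}\label{Section; Correlation}

We prove Theorem \ref{Theorem; Correlation} in Framework \ref{Framework}, with $n \ge 6$. Put
\[
 \D = \Bigl\{ (a,s) \in [0,\infty)^2 \ \Big|\ \sum_{g,k} p(g,k)\, e^{-a|g| - s|k|} < \infty \Bigr\} .
\]
This set is convex by H\"older's inequality. Since $p$ is doubly stochastic, it contains $(a,0)$ and $(0,a)$ for $a > Q$. Hence it contains every $(a,s)$ with $a + s > Q$. The main point is that this bound cannot be improved.

\subsection{The Gaussian Deformation}
For $z \in \HH$, let $\bar z = (z_1, \dots, z_n)/z_0$. The expansion
\[
 \log [z,z'] = \log z_0 + \log z_0' - \sum_{m \ge 1} (\bar z \cdot \bar z')^m / m
\]
shows that $\log[z,z']$ is conditionally negative definite. So there are an affine isometric action of $G$ on a real Hilbert space $H$ and an equivariant map $\iota \colon \HH \to H$ with $\|\iota z - \iota z'\|^2 = \log[z,z']$. We may assume that the vectors $\iota z - \iota o$ are total.

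For $\zeta = \iota z - \iota o$, the coefficient of the linear part is
\[
 \varphi_\zeta(k) = \tfrac12 (f(ko) - f(kz)), \qquad f(y) = \log([y,z]/[y,o]) .
\]
The function $f$ is smooth in $\bar y$ on the closed unit ball, and $|\overline{ko} - \overline{kz}| = O(e^{-|k|})$. Thus
\begin{equation}\label{Equation; Decay}
 \varphi_\zeta(k) = O(e^{-|k|}) .
\end{equation}

Let $\Gamma \curvearrowright \Omega$ be the Gaussian action, and let $\hat\zeta$ be the Gaussian variable of $\zeta \in H$. The Koopman representation $\kappa$ on $L^2\Omega \ominus \C$ is contained in $\bigoplus_{m \ge 1} H_\C^{\otimes m}$. For $s \ge 0$, put $w_s(k) = \exp(i \sqrt{2s}\, \hat\zeta_k)$, where $\zeta_k = \iota(ko) - \iota o$. Define a representation on $L^2\Omega$ by
\[
 \sigma_s(k) f = w_s(k)\, (f \circ k^{-1}) .
\]
It satisfies $\langle \sigma_s(k) 1, 1 \rangle = (\cosh |k|)^{-s}$.

Let $\widetilde M = M \ovt (L^\infty \Omega \rtimes \Gamma) \supset M \ovt M$. Let $\vartheta_s$ be its automorphism which fixes $M \ovt L^\infty\Omega$ pointwise and sends $1 \otimes u_k$ to $1 \otimes w_s(k) u_k$. Multiplication identifies $\rho_s = J(\sigma_s)$ with the representation
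\[
 \rho_s(g) \xi = \vartheta_s(\pi_g)\, \xi\, \pi_g^*, \quad \xi \in L^2 \widetilde M .
\]
By (\ref{Equation; J1}),
\begin{equation}\label{Equation; Vacuum}
 \langle \rho_s(g) 1, 1 \rangle = \sum_k p(g,k) (\cosh|k|)^{-s} .
\end{equation}

The symmetry $\hat\zeta \mapsto -\hat\zeta$ extends to an automorphism $\varsigma$ of $\widetilde M$ which fixes $M \ovt M$ and satisfies $\varsigma \vartheta_s \varsigma = \vartheta_s^{-1}$. Therefore $S_s \xi = \vartheta_s \varsigma (\xi^*)$ is an antiunitary involution which commutes with $\rho_s$ and fixes $1$.

\begin{lemma}\label{Lemma; Complement}
Suppose that $(a,1) \in \D$, $a > 3Q/4$, and $0 \le s_j \to 0$. In $\prod_\omega \rho_{s_j}$, the orthogonal complement of the invariant subspace $L^2(M \ovt M)$ has exponent at most $a$.
\end{lemma}

\begin{proof}
By (\ref{Equation; Decay}) and (\ref{Equation; J2}), $J(\bigoplus_m H_\C^{\otimes m})$ has exponent at most $a$. By Lemma \ref{Lemma; Uniform}, the same holds for $J(\kappa)$ and for $J(\kappa^\omega) \subset J(\kappa)^\omega$.

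Let $\sigma_\omega = \prod_\omega \sigma_{s_j}$. Let $U$ be the closed subspace generated by the uniformly bounded sequences of functions on $\Omega$. It is invariant. Since $w_{s_j}(k) \to 1$ in measure, the restriction of $\sigma_\omega$ to $U$ is the sum of $\C 1$ and a subrepresentation of $\kappa^\omega$.

Suppose $\zeta = (\zeta_j) \in U^\perp$. Pairing $\zeta_j$ with its phase, we get $\lim_\omega \|\zeta_j\|_1 = 0$. So $(|\zeta_j|)$ is a vector of $\kappa^\omega$, and its coefficient $\psi$ satisfies $|\varphi_\zeta| \le \psi$. Both $\psi$ and $\psi(l \cdot l^{-1})$ are non-negative coefficients of $\kappa^\omega$. By (\ref{Equation; J1}), the right side of (\ref{Equation; J2}) is therefore dominated by a sum of two coefficients of $J(\kappa^\omega)$. Thus $J(\sigma_\omega|_{U^\perp})$ has exponent at most $a$.

Since $J(\C 1) = L^2(M \ovt M)$, the lemma follows from Proposition \ref{Proposition; J}.
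\end{proof}

\subsection{The Bottom of the Spectrum}

\begin{lemma}\label{Lemma; Ground}
The representation $\rho_0$ has no almost invariant vectors orthogonal to $1$. For all sufficiently small $s > 0$, the following hold.
\begin{enumerate}
\item The bottom $\lambda_s$ of the spectrum of $\square_{\rho_s}$ is a simple eigenvalue, and $\lambda_s \to 0$ as $s \to 0$.
\item There are vectors $\xi_s = S_s \xi_s$ with $\dis(\xi_s)^2 \le C \lambda_s$ and $\lim_{s \to 0} \|\xi_s - 1\|_2 = 0$.
\item Write $\lambda_s = t_s (Q - t_s)$ with $0 \le t_s < Q/2$. Then $t_s \ge s$ and
\begin{equation}\label{Equation; Asymptotics}
 \sum_{g \in B_r} \sum_k p(g,k)\, e^{-s|k|} \asymp e^{(Q - t_s) r} \qquad (r \to \infty) .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Lambda$ is ICC, we have $\Delta(M)' \cap (M \ovt M) = \C$. Lemma \ref{Lemma; Complement} applies with $Q - 1 < a < Q$. It shows that the only invariant vectors in $\prod_\omega \rho_{s_j}$ are the multiples of $1$, whenever $s_j \to 0$. The choice $s_j = 0$ gives the first statement.

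There is $0 < \epsilon < Q^2/4$ such that the spectral subspace of $\square_{\rho_s}$ for $[0,\epsilon]$ has dimension at most one for all small $s$. Otherwise (P1) would give two orthonormal invariant vectors in such an ultraproduct. By (\ref{Equation; Vacuum}) and (P2), $\lambda_s \to 0$. This proves (1).

Choose a unit eigenvector $F_s$ with $S_s F_s = F_s$, and put $\xi_s = \int_D F_s$. By (P1) and the description of invariant vectors, $\xi_s \to 1$ for a suitable choice of signs. This proves (2).

For (3) we use standard facts on spherical functions \cite[Chapter IV]{Helgason}. The operator $(A_r F)(z) = \int_{d(z,z') \le r} F(z')\, dz'$ is a function of $\square_{\rho_s}$. The value of this function at $t(Q-t)$ is the integral of the spherical function $\phi_t$ over a ball of radius $r$. For $0 \le t < Q/2$, we have $\phi_t(z) \asymp e^{-t d(o,z)}$. If $\epsilon = t'(Q - t')$ with $t' < Q/2$, then every spherical function with eigenvalue at least $\epsilon$ is dominated in absolute value by $\phi_{t'}$.

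Let $F \in L^2(\rho_s)$ be equal to $1$ on $D$. For small $s$, we have $t_s < t'$ and $\langle F_s, F \rangle = \langle \xi_s, 1 \rangle \ne 0$. Hence $\langle A_r F, F \rangle \asymp e^{(Q - t_s)r}$. On the other hand,
\[
 \langle A_r F, F \rangle = \sum_g \mathrm{vol}\{ (z,z') \in D^2 \mid d(z, gz') \le r \}\, \langle \rho_s(g) 1, 1 \rangle .
\]
The terms are non-negative and $D$ is bounded, so (\ref{Equation; Vacuum}) gives (\ref{Equation; Asymptotics}). In particular, $(a,s) \in \D$ if and only if $a > Q - t_s$. This implies $t_s \ge s$.
\end{proof}

\begin{proposition}\label{Proposition; Critical}
If $(a,1) \in \D$, then $a \ge Q - 1$.
\end{proposition}

\begin{proof}
Suppose not. Since $Q > 4$, we can take $(a,1) \in \D$ with $3Q/4 < a < Q-1$.Let $s$ run through a sequence tending to $0$, and take all limits along $\omega$. By Lemma \ref{Lemma; Ground}, $\lambda_s > 0$, and the vectors
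\[
 c_s(g) = \lambda_s^{-1/2} (\rho_s(g) \xi_s - \xi_s)
\]
are bounded for each $g$. They define a cocycle $c$ for $\prod_\omega \rho_s$. We claim that $c$ is a coboundary.

By Lemmas \ref{Lemma; Complement} and \ref{Lemma; Vanishing}, the component of $c$ orthogonal to $L^2(M \ovt M)$ is a coboundary. The other component $c^0$ is given by
\[
 \langle c^0(g), x \rangle = \lim \langle c_s(g), x \rangle, \quad x \in M \ovt M .
\]
Since $S_s c_s(g) = c_s(g)$ and $\|S_s x - x^*\|_2 \to 0$, each $c^0(g)$ is self-adjoint.

We have $|\rho_s(g) \xi_s| = \rho_0(g) |\xi_s|$. The Araki--Yamagami inequality $\| |\xi| - |\eta| \|_2 \le \sqrt2 \|\xi - \eta\|_2$ holds in tracial $L^2$-spaces (cf.\ \cite{AY}). Together with the first statement of Lemma \ref{Lemma; Ground}, it allows us to write
\[
 |\xi_s| = r_s 1 + \lambda_s^{1/2} y_s ,
\]
with $r_s \to 1$ and $y_s = y_s^*$ bounded in $L^2$. We compute $\lambda_s^{-1/2} (|\rho_s(g)\xi_s|^2 - |\xi_s|^2)$ in two ways:
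\[
 c_s(g)^*\, (\rho_s(g) \xi_s) + \xi_s^*\, c_s(g)
 = 2 r_s (\rho_0(g) y_s - y_s) + \lambda_s^{1/2} (\pi_g y_s^2 \pi_g^* - y_s^2) .
\]
Both $\xi_s$ and $\rho_s(g)\xi_s$ tend to $1$ in $L^2$. Hence
\[
 \| c_s(g)^* + c_s(g) - 2 (\rho_0(g) y_s - y_s) \|_1 \to 0 .
\]
Pairing with $M \ovt M$, we get $c^0(g) = \rho_0(g) y - y$, where $y$ is the weak limit of the projections of $y_s$ onto $L^2(M \ovt M)$. This proves the claim.

Thus $c$ is the coboundary of a bounded sequence $(\eta_s)$. The vectors $\xi_s' = \xi_s - \lambda_s^{1/2} \eta_s$ satisfy $\|\xi_s'\| \to 1$ and $\dis(\xi_s')^2 / \lambda_s \to 0$. By (P2), this contradicts the fact that $\lambda_s$ is the bottom of the spectrum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem; Correlation}]
Fix $0 < s < 1$ for which Lemma \ref{Lemma; Ground} holds. Suppose $t_s > s$. Then $\D$ contains a point $(a_0, s)$ with $a_0 + s < Q$. For small $\epsilon > 0$, the segment from this point to $(0, Q + \epsilon)$ contains a point $(a,1)$ with $a < Q - 1$. This contradicts Proposition \ref{Proposition; Critical}. So $t_s = s$.

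Consider the terms of (\ref{Equation; Asymptotics}) with $|k| > r + L$, and those with $|k| < r - L$. Since $p$ is doubly stochastic, they contribute at most
\[
 C \bigl( e^{-sL} + e^{-(Q-s)L} \bigr) e^{(Q-s)r} .
\]
For a large fixed $L$, the remaining terms therefore contribute at least a positive multiple of $e^{(Q-s)r}$. It follows that $\sum_{g,k \in B_{r+L}} p(g,k)$ is at least a positive multiple of $e^{Qr}$ for all large $r$. We conclude by (\ref{Equation; Fourier}).
\end{proof}

\section{Rigidity of von Neumann Couplings}\label{Section; Couplings}

We prove Theorem \ref{Theorem; Taut}, for any $n \ge 2$. An \textbf{observable} $X$ with values in a standard Borel space is a unital projection valued measure on that space. We write $f(X)$ for its functional calculus, or for its image under a Borel map $f$. Thus a $V$-valued observable is a strongly commuting tuple of self-adjoint operators.

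\subsection{Two Lemmas}
The first lemma is a form of the relative metric ergodicity of Bader and Furman \cite{BF}.

\begin{lemma}\label{Lemma; Ergodic}
Let $\Gamma$ act on a von Neumann algebra $\N$ with separable predual. Suppose that there is a faithful normal positive equivariant map $\E \colon \N \to L^\infty \Sp$, for instance an invariant faithful normal finite trace. Then every bounded measurable equivariant map $T \colon \Sp \to \N$ is essentially constant.
\end{lemma}

\begin{proof}
The function $f(\theta_1, \theta_2, \theta_3) = \E(|T(\theta_1) - T(\theta_2)|^2)(\theta_3)$ is bounded and $\Gamma$-invariant. Let $D_G$ be a bounded fundamental domain for $\Gamma \backslash G$. The integral $\int_{D_G} f(g\theta_1, g\theta_2, g\theta_3)\, dg$ is $G$-invariant. Since $G$ is transitive on distinct triples, it is a constant $c$ almost everywhere.

Let $\nu_\epsilon$ be the normalized restriction of $\nu \times \nu$ to the $\epsilon$-neighborhood of the diagonal. Integrating against $\nu_\epsilon \times \nu$, we get
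\[
 c \le C \int_{D_G} \int \| T(g\theta_1) - T(g\theta_2) \|_{\nu \circ \E}^2\, d\nu_\epsilon\, dg ,
\]
where the norm is the GNS norm of $\nu \circ \E$. The marginals of $\nu_\epsilon$ equal $\nu$, and continuous maps are dense among square integrable Hilbert space valued maps. So the inner integral tends to $0$ with $\epsilon$. Hence $c = 0$, and faithfulness gives the conclusion.
\end{proof}

\begin{lemma}\label{Lemma; Commutativity}
Let $X(x)$ and $Y(y)$, for $x, y \in \Cone$, be measurable fields of $\Cone$-valued observables on a separable Hilbert space. Suppose that
\[
 [X(x), y] = [x, Y(y)] \quad \text{for a.e. } (x,y) .
\]
Then there is a unique $\mathrm{End}(V)$-valued observable $T$ with $X(x) = Tx$ for a.e.\ $x$.
\end{lemma}

\begin{proof}
For $a, b \in V$, put $U(x,b) = \exp i[X(x), b]$ and $U'(a,y) = \exp i[a, Y(y)]$. These are unitary representations of $V$ in the variables $b$ and $a$. For a.e.\ $(x,y)$ we have
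\begin{equation}\label{Equation; Exchange}
 U(x, ty) = U'(tx, y), \quad t \in \R .
\end{equation}
Choose a generic basis $y_0, \dots, y_n \in \Cone$ of $V$. Then $U(x, \sum t_j y_j) = \prod_j U'(t_j x, y_j)$ for a.e.\ $x$. So $U$ has a jointly strongly continuous version on $\Cone \times V$, and likewise for $U'$. We use these versions. They are still representations in $b$ and $a$, and they satisfy (\ref{Equation; Exchange}) everywhere.

Let $x, y \in \Cone$, and let $a \in x^\perp$, $b \in y^\perp$. These vectors are tangent to the cone. So there are $a_\epsilon \to a$ and $b_\epsilon \to b$ such that $x_\epsilon = x + \epsilon a_\epsilon$ and $y_\epsilon = y + \epsilon b_\epsilon$ lie in $\Cone$. Using additivity and (\ref{Equation; Exchange}), we get
\begin{align*}
 U(x_\epsilon, y_\epsilon / \epsilon) &= U'(x/\epsilon, y)\, U'(a_\epsilon, y)\, U(x_\epsilon, b_\epsilon), \\
 U'(x_\epsilon / \epsilon, y_\epsilon) &= U(x, y/\epsilon)\, U(x, b_\epsilon)\, U'(a_\epsilon, y_\epsilon) .
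\end{align*}
The left sides are equal, and so are the first factors on the right. We cancel those factors and let $\epsilon \to 0$. It follows that $U'(a,y)$ commutes with $U(x,b)$. In other words, the image of $X(x)$ in $V/\R y$ commutes with the image of $Y(y)$ in $V/\R x$.

The quotient map $V \to V/\R y$ is injective on $\Cone \setminus \R y$. Indeed, if $x'$ and $x' + ty$ are both isotropic, then $t[x',y] = 0$. Moreover, an observable gives non-zero mass to at most countably many rays. Thus, for a.e.\ $(x,y)$, passing to these quotients does not change the algebras generated by $X(x)$ and $Y(y)$, and the two observables commute.

By continuity, every $U(x,b)$ commutes with every $U'(a,y)$. Each of them is a product of operators of the other kind, so together they generate an abelian algebra. Choose a generic basis $x_0, \dots, x_n \in \Cone$, and define $T$ in this algebra by $Tx_j = X(x_j)$. By linearity, $[Tx, y] = [x, Y(y)]$ for all $x$ and a.e.\ $y$. Hence $Tx = X(x)$ for a.e.\ $x$. Uniqueness is clear.
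\end{proof}

\subsection{An Operator Valued Measure}
From now on, $\M$ is an ergodic self-coupling satisfying (\ref{Equation; Hypothesis}).

We recall a fact on traces (cf.\ \cite{IPR}). Suppose that $\gamma$ is a trace preserving $\Gamma$-action, and that the translates of each of two projections $e, e'$ sum to $1$. If $x$ is $\gamma$-invariant, then
\[
 \Tr(e x^* x e) = \sum_g \|\gamma_g(e') x e\|_2^2 = \sum_g \|e' x \gamma_{g^{-1}}(e)\|_2^2 = \Tr(e' x x^* e') .
\]
So $\Tr(e \cdot e)$ is a faithful normal trace on the fixed point algebra, and it does not depend on $e$. It is therefore invariant under trace preserving automorphisms which commute with $\gamma$. In particular, $\M^\alpha$ and $\M^\beta$ have finite traces, invariant under $\beta$ and $\alpha$ respectively. Lemma \ref{Lemma; Ergodic} and ergodicity give:
\begin{enumerate}
\item[(E)] Every bounded measurable $\alpha$-equivariant map $\Sp \to \M^\beta$ is a constant scalar. The same holds with $\alpha$ and $\beta$ exchanged.
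\end{enumerate}

For $f \in C_c((V \setminus \{0\})^2)$, put
\[
 \mu_r(f) = e^{-Qr} \sum_{g,k} f(e^{-r} go, e^{-r} ko)\, \alpha_g \beta_k(e) \in \M .
\]
The sum of $\alpha_g \beta_k(e)$ over either variable is $1$, so these operators are uniformly bounded for $r \ge 0$. Let $\mu(f)$ be their weak$^*$ average for a translation invariant mean concentrated at $r = +\infty$.

By (\ref{Equation; Counting}), $\mu$ is a positive $\M$-valued measure on $\Cone \times \Cone$, and both marginals are at most $dx \cdot 1$. It satisfies
\[
 \alpha_g \beta_k (\mu(A)) = \mu((g,k) A), \qquad \mu(rA) = r^Q \mu(A) .
\]
It is not zero. Indeed, the terms of the sum in (\ref{Equation; Hypothesis}) with $\min(|g|,|k|) < r - L$ contribute at most $Ce^{Q(r-L)}$. The other terms correspond to points in a fixed compact subset of $(V \setminus \{0\})^2$.

Let $\PP$ be the algebra of $F \in L^\infty\Cone \ovt \M$ with $F(gx) = \alpha_g(F(x))$. It carries the action $\beta$, and the faithful normal $\beta$-invariant trace
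\[
 \Tr_\PP(F) = \int_\Cone \Tr(e F(x) e)\, dx .
\]
The dilations $(d_r F)(x) = F(x/r)$ multiply this trace by $r^Q$. Let $\PP_0$ be their fixed point algebra. By (E), $\PP_0^\beta = \C$.

For a bounded Borel function $f$ on $\Cone$, let $\Phi(f) \in \PP$ be the density of the measure $A \mapsto \mu(1_A \otimes f)$. Then
\[
 \beta_k \Phi(f) = \Phi(f \circ k^{-1}), \qquad d_r \Phi(f) = \Phi(d_r f) .
\]
So $\Phi(1)$ is a non-zero scalar. We rescale $\mu$ so that $\Phi(1) = 1$. By symmetry, the second marginal of $\mu$ is also a scalar multiple of the invariant measure. Hence there is $0 < c < \infty$ with
\begin{equation}\label{Equation; Marginal}
 \Tr_\PP(\Phi(f)) = c \int_\Cone f(y)\, dy, \quad f \ge 0 .
\end{equation}

\begin{lemma}\label{Lemma; Double}
Every bounded measurable map $T \colon \Sp \times \Sp \to \M$ with $T(g\theta, k\theta') = \alpha_g \beta_k (T(\theta, \theta'))$ is a constant scalar.
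\end{lemma}

\begin{proof}
For $F \in \PP_0$, define $\E(F)$ by
\[
 \int_\Cone f\, \E(F)\, dy = \Tr_\PP(\Phi(f) F), \quad f \in C_c(\Cone) .
\]
By (\ref{Equation; Marginal}), this is a bounded function on $\Cone$. It is dilation invariant, so it belongs to $L^\infty\Sp$. The map $\E$ is positive, normal and $\beta$-equivariant. It is faithful because $\Phi(1) = 1$.

Apply Lemma \ref{Lemma; Ergodic} to $\theta' \mapsto T(\cdot, \theta') \in \PP_0$. We see that $T$ does not depend on $\theta'$. It therefore takes values in $\M^\beta$, and (E) applies.
\end{proof}

\subsection{The Boundary Map}

\begin{proposition}\label{Proposition; Boundary}
There is a measurable field $X(x)$, $x \in \Cone$, of $\Cone$-valued observables in $\M$ such that, almost everywhere,
\[
 X(rx) = r X(x), \qquad \alpha_g \beta_k (X(x)) = k^{-1} X(gx) .
\]
\end{proposition}

\begin{proof}
We first construct the direction of $X$. The positive bimeasure $\Tr_\PP(\Phi(f) \Phi(f'))$ defines a Radon measure $m$ on $\Cone \times \Cone$. It is invariant under the diagonal $\Gamma$-action, and its marginals are $c\, dy$. We claim that $m$ is concentrated on proportional pairs.

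Let $K$ be a compact set of non-proportional pairs. The action on such pairs is proper, because $(y,y') \mapsto (y + y')/\sqrt{2[y,y']}$ is a continuous equivariant map to $\HH$. So $\sum_k 1_{kK} \le N$ for some $N$. Take $R$ such that $\Gamma o$ is $R$-dense, and let $A = \{ y \in \Cone \mid e^{-R} \le y_0 \le e^R \}$. Each horosphere $\{ z \mid [y,z] = 1 \}$ is unbounded, so it passes within distance $R$ of infinitely many points $k^{-1} o$. For those $k$ we have $ky \in A$. Since
\[
 \int_K \#\{ k \mid ky \in A \}\, dm(y,y') \le N m(A \times \Cone) < \infty ,
\]
we get $m(K) = 0$, as claimed.

Regard functions on $\Sp$ as functions on $\Cone$. By the claim and the faithfulness of $\Tr_\PP$, we have $\Phi(1_A) \Phi(1 - 1_A) = 0$ for Borel sets $A \subset \Sp$. So $\Phi(1_A)$ is a projection, and $1_A$ lies in the multiplicative domain of $\Phi$. We get an $\Sp$-valued observable $\Xi$ in $\PP_0$ such that
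\[
 \Phi(f f') = f(\Xi) \Phi(f') = \Phi(f') f(\Xi)
\]
for bounded Borel functions $f$ on $\Sp$ and $f'$ on $\Cone$.

Next we construct the radial part. Let $j_k(y) = [y, ko]/[y,o]$, which is a function on $\Sp$. For $t \in \R$, let $\mathcal{E}_t$ be the space of those $F \in \PP$ which commute with $\Xi$ and satisfy
\[
 d_r F = r^{-it} F, \qquad \beta_k(F) = j_k(\Xi)^{it} F .
\]
Then $\mathcal{E}_t \mathcal{E}_{t'} \subset \mathcal{E}_{t+t'}$, $\mathcal{E}_t^* = \mathcal{E}_{-t}$ and $\mathcal{E}_0 = \C$. So each $\mathcal{E}_t$ is either zero or spanned by a unitary.

The element $\Phi([\,\cdot\,, o]^{it})$ lies in $\mathcal{E}_t$, and it tends strongly to $1$ as $t \to 0$. Hence every $\mathcal{E}_t$ is non-zero, and these lines form a continuous projective representation of $\R$. Such a representation lifts to a unitary group \cite{Bargmann}. Thus there is a non-singular positive operator $Z$ with $Z^{it} \in \mathcal{E}_t$. The $\Cone$-valued observable with direction $\Xi$ and zeroth coordinate $Z$ disintegrates into the required field.
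\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem; Taut}]
Take $X$ as in Proposition \ref{Proposition; Boundary}. Exchanging $\alpha$ and $\beta$, we also get a field $Y$ with $Y(ry) = rY(y)$ and $\alpha_g \beta_k (Y(y)) = g^{-1} Y(ky)$. The positive operators
\[
 h_1(x,y) = [X(x), y], \qquad h_2(x,y) = [x, Y(y)]
\]
are non-singular almost everywhere, since an observable gives non-zero mass to only countably many rays. Both are homogeneous of degree one in each variable, and $\alpha_g \beta_k (h_j(x,y)) = h_j(gx, ky)$.

By Lemma \ref{Lemma; Double}, $h_1^{it} h_2^{-it}$ is a constant scalar for each $t$. These scalars form a continuous character of $\R$. So $h_1 = h_2$ after we multiply $Y$ by a positive constant.

Lemma \ref{Lemma; Commutativity} gives an $\mathrm{End}(V)$-valued observable $T$ in $\M$ with $X(x) = Tx$. By uniqueness, $\alpha_g \beta_k(T) = k^{-1} T g$. Almost every value of $T$ maps $\Cone$ into $\Cone \cup \{0\}$. A quadratic form which vanishes on $\Cone$ is a multiple of the Lorentz form. So $[Tx, Tx] = \varrho\, [x,x]$ for an observable $\varrho \ge 0$. This observable is invariant under $\alpha$ and $\beta$, hence constant.

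Suppose $\varrho = 0$. Then the range of $T$ is an isotropic line, which gives a $\beta$-equivariant $\Sp$-valued observable in $\M^\alpha$. Its distribution for the finite trace of $\M^\alpha$ is a $\Gamma$-invariant measure on $\Sp$. No such measure exists.

Hence $\varrho > 0$, and $\varrho^{-1/2} T$ takes values in $G$. Its spectral measure $q$ has the required property.
\end{proof}

\section{\texorpdfstring{W$^*$}{W*}-superrigidity}\label{Section; Superrigidity}

We use two known results.
\begin{enumerate}
\item[(PV)] Popa--Vaes \cite[Theorem 1.4]{PV}. Let $\Gamma$ be weakly amenable and bi-exact, let $N$ be a tracial von Neumann algebra, and let $A \subset N \ovt L\Gamma$ be an amenable subalgebra. Then either $A \prec N \otimes 1$ in Popa's sense, or the algebra generated by the normalizer of $A$ is amenable relative to $N \otimes 1$.
\item[(IPV)] Ioana--Popa--Vaes \cite[Theorem 3.1]{IPV}. Let $\Gamma, \Lambda$ be ICC groups with $L\Gamma = L\Lambda$. If $\inf_g \max_h |\tau(u_g v_h^*)| > 0$, then $u_g = \chi(g) w v_{\phi(g)} w^*$ for an isomorphism $\phi$, a character $\chi$ and a unitary $w$.
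\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Theorem; Main}]
We identify the two algebras and work in Framework \ref{Framework}. Let $\M = M \ovt \mathcal{B}(\ell^2\Gamma)$, with its usual trace, and let $e$ be the Jones projection of $M \otimes 1 \subset M \ovt M$. Let $\alpha_g = \Ad \pi_g$, and let $\beta$ be conjugation by the right regular representation of $\Gamma$.

Clearly $\sum_k \beta_k(e) = 1$. The projections $\alpha_g(e)$ are orthogonal, since $e \Delta(x) e = \tau(x) e$. They sum to $1$, since $\Delta(M)(M \otimes 1)$ is total in $L^2(M \ovt M)$. Moreover,
\[
 \M^\beta = M \ovt M, \qquad \M^\alpha \cap \M^\beta = \Delta(M)' \cap (M \ovt M) = \C, \qquad \Tr(e\, \alpha_g \beta_k(e)) = p(g,k) .
\]
By (\ref{Equation; Fourier}) and Theorems \ref{Theorem; Correlation} and \ref{Theorem; Taut}, the coupling is taut. Let $q$ be the corresponding measure.

We show that $q$ has an atom. Its values on left $\Gamma$-invariant sets generate an abelian algebra $A \subset M \ovt M$, which is normalized by the $\pi_g$. The algebra $\Delta(M)$ is not amenable relative to $M \otimes 1$. Indeed, a $\Delta(M)$-central state on $\M$, restricted to the algebra generated by the $\alpha_g(e)$, would be an invariant mean on $\Gamma$. The flip fixes $\Delta(M)$, so the same holds for $1 \otimes M$. By (PV),
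\[
 A \prec M \otimes 1, \qquad A \prec 1 \otimes M .
\]
The normalizer of $A$ has trivial relative commutant. So both intertwinings are strong, and together they give $A \prec \C$ \cite[Lemmas 2.4 and 2.8]{DHI}. Thus $A$ has a minimal projection. This means that $q(\Gamma g_1) \ne 0$ for some $g_1 \in G$.

The projections $q(\Gamma g_1 g)$, $g \in \Gamma$, have the same trace in $M \ovt M$. Hence $\Gamma g_1 \Gamma$ is a finite union of distinct cosets $\Gamma g_1, \dots, \Gamma g_m$. Put $q_1 = q(\{g_1\})$ and $q_* = q(\{g_1, \dots, g_m\})$. These are non-zero projections of finite trace, because $\Tr(q(\{g_j\})) = \Tr(e\, q(\Gamma g_j))$. Choose a finite set $F \subset \Gamma$ such that $P = \sum_{l \in F} \beta_l(e)$ satisfies
\[
 \|(1 - P) q_*\|_2 \le \|q_1\|_2 / 4 .
\]

Let $g \in \Gamma$. There is $k \in \Gamma$ with $q' = \alpha_g \beta_k(q_1) \le q_*$. Then
\[
 \| P\, \alpha_g \beta_k(P) \|_2 \ge \|q'\|_2 - \|(1-P) q'\|_2 - \|(1 - \alpha_g \beta_k(P)) q'\|_2 \ge \|q_1\|_2 / 2 .
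\]
The square of the left side is a sum of $|F|^2$ numbers of the form $p(g,k')$. Each of them is at most $\max_h b(g,h)$. Therefore
\[
 \max_h |\tau(u_g v_h^*)|^2 \ge \frac{\Tr(q_1)}{4|F|^2}, \quad g \in \Gamma .
\]
The theorem follows from (IPV).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary; Main}]
Assertion (1) follows from Theorem \ref{Theorem; Main} and Mostow rigidity \cite{Mostow}.

For (2), it remains to decide when $u_g \mapsto \chi(g) u_{\phi(g)}$ is inner. Suppose that a unitary $w$ implements it. Then the absolute values of the Fourier coefficients of $w$ are invariant under $k \mapsto \phi(g) k g^{-1}$. So any two elements $k, l$ of the support have finite orbits, and $l^{-1} k$ has a finite conjugacy class. Since $\Gamma$ is ICC, $w$ is a multiple of some $u_k$. Thus $\phi$ is inner and $\chi = 1$.

For (3), the algebra $C^*_\lambda(\Gamma)$ has a unique tracial state, because $\Gamma$ has trivial amenable radical \cite{BKKO}. An isomorphism therefore preserves the canonical traces, and it extends to $L\Lambda \cong L\Gamma$.
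\end{proof}

\end{document}
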